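\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Er}{E_{\rm r}}
\newcommand{\Esp}{E_{\rm sp}}
\newcommand{\Rc}{R_{\rm crit}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\eps}{\epsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}
\title{List Decoding -- Exact Error Exponents Below the Critical Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the reliability function of list decoding with a fixed list size $L$, for discrete memoryless channels with positive transition probabilities. We first derive a converse bound for weak channels, together with a reduction of an arbitrary channel to a weak one. Two consequences follow. First, the random coding exponent is the reliability function at all rates above $C/L^3$, where $C$ depends only on the channel, although the critical rate is of order $1/L^2$. The order $1/L^3$ is optimal, because expurgation does strictly better below $c/L^3$. Second, under ordinary decoding ($L=1$), the random coding exponent of every such channel is tight on an interval of rates below the critical rate. The same holds for every $L$ under a rank condition, which all binary--input channels in this class satisfy.
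\end{abstract}

\section{Introduction}

A list decoder, in the sense of Elias \cite{Elias} and Wozencraft \cite{Woz}, names $L$ messages and errs when the transmitted message is not among them. This paper concerns the best error exponent $E^*(R,L)$ attainable at rate $R$ over a discrete memoryless channel (DMC), when $L$ does not grow with the block length.

Our starting point is the work of Merhav \cite{Merhav}, which settles the case of exponentially large lists. For fixed $L$, it shows that the random coding exponent $\Er(R,L)$ is exact for the \emph{average} fixed composition code, and it gives an expurgated exponent in terms of multi--information. It leaves open at which rates the \emph{best} code can do better than the average one.

For a general DMC the answer is known at the two ends of the range of rates. Above the critical rate $\Rc(L)$, the random coding exponent meets the sphere--packing bound \cite{SGB}. At zero rate the expurgated exponent is tight \cite{SGB,Blinovsky,BD}. In between, there are the straight--line bound \cite{SGB} and the converse bounds of Bondaschi and Dalai \cite{BD} and, for $L=1$, of Somekh--Baruch \cite{SB}. The results closest to ours concern $L=1$ and two particular channels. For the binary symmetric channel and the Gaussian channel, Barg and McGregor \cite{BM} and Burnashev \cite{Bur1,Bur2} proved that random coding is optimal on explicit intervals below the critical rate, using linear programming bounds on distance distributions \cite{MRRW,Litsyn}. We know of no such result for a general DMC, or for $L\ge2$.

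Let $R^*(L)$ be the infimum of the rates beyond which $E^*(\cdot,L)=\Er(\cdot,L)$. For every DMC $W$ with positive entries and positive capacity, we prove the following.
\begin{enumerate}
\item There are constants $c,C>0$, depending only on $W$, such that
\[
c/L^3\le R^*(L)\le C/L^3\qquad\text{for all }L\ge1
\]
(Theorems 2 and 4). Since $\Rc(L)$ is of order $1/L^2$, this determines the reliability function on all but a fraction $O(1/L)$ of the interval $(0,\Rc(L))$.
\item The strict inequality $R^*(L)<\Rc(L)$ holds for $L=1$. It holds for any given $L$ if the matrix $[W(y|x)^{1/(L+1)}]$ has linearly independent rows (Theorem 3).
\end{enumerate}

Several of our tools are borrowed. Revealing an auxiliary output that leaves a short list of candidates is the method of \cite{SB}, and of the straight--line bound before it. Symmetrization by Ramsey's theorem goes back to Koml\'os \cite{Komlos} and was applied to error exponents by Blinovsky; see \cite{BD}. The use of positive semidefinite kernels follows the linear programming method \cite{MRRW,Litsyn} and the moment bounds of Welch \cite{Welch}. We also pass to nested neighborhoods, as Erd\H{o}s and Szekeres did, and count common neighbors, as K\H{o}v\'ari, S\'os and Tur\'an did. The main new ingredient is a smoothed kernel that loses nothing in the exponent and can be applied $L$ times in succession.

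The paper is organized as follows. Section 2 contains notation and background. In Section 3 we give the general converse (Subsection 3.1) and specialize it to large lists (Subsection 3.2) and to a given list size (Subsection 3.3). Section 4 makes the comparison with the expurgated exponent, and Section 5 states what remains open. The general converse is proved in the Appendix.

\section{Notation Conventions, Problem Formulation and Preliminaries}

\subsection{Notation Conventions}

Logarithms are natural, and $k=L+1$ throughout. Words of length $n$ are in bold face, and $t$ indexes their coordinates. The letters $c,C$ denote positive constants that may change from line to line. Unless stated otherwise they depend only on $W$. We write $a\asymp b$ for $cb\le a\le Cb$. The Euclidean norm of a vector $v$ is $|v|$. For kernels, $K\preceq K'$ means that $K'-K$ is positive semidefinite (PSD).

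\subsection{Problem Formulation}

The channel $W$ has finite alphabets $\cX,\cY$, positive capacity, and $W(y|x)>0$ for all $x,y$. A code is an indexed family of $M$ words. Repetitions are allowed, and ``distinct codewords'' means distinct indices. Let $P_e$ be the average probability of list error under optimal decoding. Then $E^*(R,L)$ is the $\limsup$ of $-\frac1n\ln P_e$ for the best codes of size $\lceil e^{nR}\rceil$.

Let $E^*(R,L,Q)$ be the supremum of the same $\limsup$ over sequences of fixed composition codes, of any increasing lengths, whose rates tend to $R$ and whose compositions tend to $Q$. Passing to the largest fixed composition subcode gives $E^*(R,L)\le\sup_QE^*(R,L,Q)$.

\subsection{Preliminaries}

Put $E_0(\rho,Q)=\min_V[D(V\|W|Q)+\rho I(Q,V)]$, and
\[
\Er(R,L,Q)=\max_{0\le\rho\le L}[E_0(\rho,Q)-\rho R],\qquad
\Esp(R,Q)=\sup_{\rho\ge0}[E_0(\rho,Q)-\rho R].
\]
Their maxima over $Q$ are $\Er(R,L)$ and $\Esp(R)$. These are continuous for $R>0$, and $\Rc(L)$ is the least rate beyond which they agree. We use the random coding bound \cite{Merhav} and the sphere--packing bound for lists of fixed size \cite{SGB,CK}:
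\begin{equation}\label{known}
E^*(R,L)\ge\Er(R,L),\qquad E^*(R,L,Q)\le\Esp(R,Q)\qquad(R>0).
\end{equation}

A \emph{triple} $(Q,q,\ell)$ consists of distributions $Q$ on $\cX$ and $q>0$ on $\cY$, and positive functions $\ell_x$ on $\cY$ with $\E_q\ell_x=1$ and $\sum_xQ(x)\ell_x\equiv1$. It describes the channel $q(y)\ell_x(y)$ with input law $Q$ and output law $q$. We write
\[
\chi=\sum_xQ(x)\Var_q\,\ell_x,\qquad \ell_{\bx}(\by)=\prod_t\ell_{x_t}(y_t),\qquad \Lambda=\ln\ell .
\]

Let $\rho>0$ and $\nu=1+\rho$. Since $I(Q,V)=\min_qD(V\|q|Q)$, we have
\[
E_0(\rho,Q)=\min_q\Big[-\nu\sum_xQ(x)\ln\sum_yW(y|x)^{1/\nu}q(y)^{\rho/\nu}\Big].
\]
The objective is strictly convex. Its minimizer $q$ is therefore unique and continuous in $(\rho,Q)$, and it is positive. The optimal $V$ defines the \emph{tilted triple}, in which $\ell_x$ is proportional to $(W(\cdot|x)/q)^{1/\nu}$ for every $x\in\cX$. Thus
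\begin{equation}\label{tilt}
W(y|x)=\frac{q(y)\ell_x(y)^\nu}{\E_q\ell_x^\nu},\qquad E_0(\rho,Q)=\sum_xQ(x)\ln\E_q\ell_x^\nu .
\end{equation}
Its mutual information $I_\rho(Q)$ is continuous, and is the derivative of the concave function $E_0(\cdot,Q)$.

The ratios $\ell_x/\ell_{x'}$ are at most $(\min W)^{-2/\nu}$. Hence $|\Lambda_x|\le C/\nu$, and $q\ge c$ by (\ref{tilt}). For $\nu\ge2$, Taylor's formula gives
\begin{equation}\label{sizes}
I_\rho(Q)\asymp\chi\le C/\nu^2,\qquad E_0(\rho,Q)\le C\nu^2\chi,\qquad
\Esp(R,Q)\le D(q\|W|Q)\le E_0(\rho,Q)+C/\nu .
\end{equation}

If $R\ge I_L(Q)$, then $\Esp(R,Q)=\Er(R,L,Q)$. Otherwise $\Er(R,L,Q)=E_0(L,Q)-LR<\Esp(R,Q)$. Let $e_1=\max_QE_0(1,Q)>0$. For $R\le e_1/2$ we have $\Er(R,L)\ge e_1/2$. By (\ref{sizes}) with $\rho=L$,
\begin{equation}\label{opt}
\text{for }R\le e_1/2,\text{ every maximizer $Q$ of }\Er(R,L,Q)\text{ has }I_L(Q)\asymp\chi\asymp k^{-2}.
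\end{equation}
In particular, $\Rc(L)\asymp L^{-2}$.

Given a triple and a code $\cC$, let $\ell_{(1)}(\by)\ge\ell_{(2)}(\by)\ge\cdots$ be the values of $\ell_{\bx}(\by)$ over the codewords. Define
\[
F_\nu(\cC)=\E_{q^n}\sum_{i\ge k}\ell_{(i)}^\nu .
\]
The sum is superadditive over disjoint subcodes, for each $\by$. The optimal list consists of the $L$ most likely codewords. So, for the tilted triple and compositions tending to $Q$,
\begin{equation}\label{PeF}
P_e=M^{-1}e^{-nE_0(\rho,Q)+o(n)}F_\nu(\cC).
\end{equation}

For $k$ words $\bx_1,\dots,\bx_k$, let $Z(s)=\ln\E_{q^n}\prod_i\ell_{\bx_i}^{s_i}$, and let $q^s$ be the product measure proportional to $q^n\prod_i\ell_{\bx_i}^{s_i}$. The next two lemmas are standard; compare \cite{BD}.

\begin{lemma}\label{kwords}
Let $s$ minimize $Z$ over $\{s\ge0,\ \sum_is_i=\nu\}$, and let $a=\min_i\E_{q^s}\Lambda_{\bx_i}$. Then $s\cdot\nabla Z(s)=\nu a$. If $q^s(\Omega)\to1$, then
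$\E_{q^n}[1_\Omega\min_i\ell_{\bx_i}^\nu]\ge e^{Z(s)-o(n)}$.
\end{lemma}

\noindent{\it Proof.} By optimality, $\partial_iZ(s)=\E_{q^s}\Lambda_{\bx_i}$ equals $a$ whenever $s_i>0$. With $q^s$--probability tending to one, every $\Lambda_{\bx_i}$ is within $n^{2/3}$ of its mean. On that event,
\[
q^n\min_i\ell_{\bx_i}^\nu=q^s\exp\Big\{Z(s)-\sum_is_i\Lambda_{\bx_i}+\nu\min_i\Lambda_{\bx_i}\Big\}\ge q^se^{Z(s)-o(n)}.\qquad\Box
\]

\begin{lemma}\label{exch}
Let $\cC_n$ be codes with sizes tending to infinity. Along a subsequence one can select distinct codewords $\bx_1,\bx_2,\dots$ so that, for each $p$, the joint type of the first $p$ tends to the law of $X_1,\dots,X_p$. Here the $X_i$ are i.i.d.\ given a random distribution $\mu$. Along this subsequence,
\[
\tfrac1n\ln F_\nu(\cC_n)\ge\E\ln\E_q\prod_{i=1}^k\ell_{X_i}^{\nu/k}-o(1).
\]
\end{lemma}

\noindent{\it Proof.} Color increasing $p$--tuples by their quantized joint types. Ramsey's theorem and a diagonal argument produce a limiting random sequence all of whose subsequences have the same law. Such a sequence is conditionally i.i.d., by the theorem of de Finetti and Ryll--Nardzewski \cite[Theorem 1.1]{Kal}. The limit of $Z/n$ is convex and symmetric, so it is minimized at $s_i=\nu/k$. Now apply Lemma \ref{kwords}. $\Box$

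\section{Converse Bounds Below the Critical Rate}

\subsection{A General Converse Bound}

Let $A\ge2$. Call a triple \emph{$(A,\eps)$--weak} if
\[
|\Lambda_x|\le A/k\ \text{ and }\ \Var_q\,\ell_x\le\eps\ \text{ for all }x,\qquad \chi\ge\eps/A,\qquad k^2\eps\le A,
\]
and at least one of the following holds:
\begin{itemize}
\item[(a)] $|\Lambda_x|\le A\sqrt\eps$ for all $x$;
\item[(b)] $k\le A$, and $\Var_q(\sum_xv_x\ell_x)\ge(\eps/A)\min_{\lambda}|v-\lambda Q|^2$ for all $v\in\mathbb R^{\cX}$;
\item[(c)] $k=2$.
\end{itemize}

\begin{theorem}\label{weak}
There are $B,\eps_0>0$, depending only on $A$ and $|\cX|$, with the following property. Let $k\ge2$, let the triple be $(A,\eps)$--weak with $\eps\le\eps_0$, and put $r=B\eps^{3/2}$. Then every sequence of codes of size $M=e^{n(r+o(1))}$, whose codewords have types tending uniformly to $Q$, satisfies
\[
F_k(\cC)\ge M^ke^{-o(n)}.
\]
\end{theorem}

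The proof is in the Appendix. For a tilted triple with $\rho=L$, the conclusion and (\ref{PeF}) give the exponent $E_0(L,Q)-Lr$ of the random coding line. The sphere--packing argument reaches that line only at the rate $I_L(Q)\asymp\eps$, which is much larger than $r$.

To apply the theorem to other channels, we reveal part of the output. Take the tilted triple with parameter $\rho$, and a function $\tau:\cY\to(0,1]$. Put
\[
\pi=\E_q\tau,\qquad q^*=q\tau/\pi,\qquad \ell_x^*=\ell_x/\E_{q^*}\ell_x,\qquad Q^*(x)=Q(x)\E_{q^*}\ell_x .
\]
Then $(Q^*,q^*,\ell^*)$ is a triple. Its quantities are marked by a star, and $I^*$ is its mutual information.

\begin{lemma}\label{genie}
Let $r\ge0$ and $f$ be such that $F^*_\nu\ge Me^{nf-o(n)}$ for all sequences of codes with $M\to\infty$, $M=e^{n(r+o(1))}$, and types tending uniformly to $Q^*$. If $0<I_\rho(Q)-R<\pi(I^*-r)$, then
\[
E^*(R,L,Q)\le E_0(\rho,Q)-\rho R-\frac{I_\rho(Q)-R}{I^*-r}\,(f-\rho r).
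\]
\end{lemma}

\noindent{\it Proof.} Let $U$ be obtained from $Y$ by erasing it with probability $\tau(Y)$. Under the law $Q(x)q(y)\ell_x(y)$, the chain rule gives $I_U:=I(X;U)=I_\rho(Q)-\pi I^*$. The hypothesis on $R$ implies $R>I_U+\pi r$. Let $\lambda_x(u)$ equal $\ell_x(u)$ if $u$ is not an erasure, and $\E_{q^*}\ell_x$ if it is.

Draw the output from $q^n$ and erase its coordinates independently, obtaining $\bu$. Given $\bu$, the erased outputs are i.i.d.\ with law $q^*$. Moreover, $\ell_{\bx}$ is the product of $\lambda_{\bx}(\bu)$ and the function $\ell^*$ of the erased coordinates.

Let $\mathcal D_{\bu}$ consist of the codewords whose joint type with $\bu$ is within a slowly vanishing distance of the law of $(X,U)$. For these codewords $\lambda_{\bx}(\bu)=e^{nI_U+o(n)}$. There are $n(\pi+o(1))$ erased coordinates, and the types on them tend to $Q^*$. The law of large numbers and a change of measure give $\E|\mathcal D_{\bu}|\ge Me^{-nI_U-o(n)}$.

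Split $\mathcal D_{\bu}$ into groups of size $N=\lceil e^{n\pi r}\rceil+n$, discarding the remainder. The hypothesis holds uniformly over the groups, since it can be applied to the worst group for each $n$. By superadditivity,
\[
F_\nu(\cC)\ge e^{n\nu I_U-o(n)}\Big(\frac{\E|\mathcal D_{\bu}|}{N}-1\Big)Ne^{n\pi f}\ge Me^{n(\rho I_U+\pi f)-o(n)} .
\]
By (\ref{PeF}), $E^*(R,L,Q)\le E_0(\rho,Q)-\rho I_U-\pi f$. Multiplying $\tau$ by a constant less than one lowers $\pi$ and does not change the starred triple. Let $\pi$ decrease to $(I_\rho(Q)-R)/(I^*-r)$, so that $I_U$ tends to $R-\pi r$. $\Box$

\subsection{Large Lists}

\begin{theorem}\label{large}
There is a constant $C$, depending only on $W$, such that $E^*(R,L)=\Er(R,L)$ for all $L\ge1$ and all $R\ge C/L^3$.
\end{theorem}

\noindent{\it Proof.} By enlarging $C$ we may assume that $L$ is large, since both exponents vanish above capacity. We show that $E^*(R,L,Q)\le\Er(R,L)$ for every $Q$. If $R\ge I_L(Q)$, this follows from (\ref{known}). So let $R<I_L(Q)$. By (\ref{sizes}), $R\le e_1/2$.

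If $E_0(L,Q)\le e_1/4$, then (\ref{sizes}) gives $\Esp(R,Q)\le e_1/2\le\Er(R,L)$. Otherwise $\chi\ge c/k^2$. The tilted triple with $\rho=L$ is then $(A,\eps)$--weak of type (a), with $\eps\asymp k^{-2}$ and with $A$ depending only on $W$. Theorem \ref{weak} supplies the hypothesis of Lemma \ref{genie} with $\tau\equiv1$, $r\asymp k^{-3}$ and $f=Lr$. Hence $E^*(R,L,Q)\le E_0(L,Q)-LR$ for $r<R<I_L(Q)$. $\Box$

\subsection{A Given List Size}

\begin{theorem}\label{fixed}
Suppose that $L=1$, or that the matrix $[W(y|x)^{1/(L+1)}]$, with rows indexed by $x$, has linearly independent rows. Then $R^*(L)<\Rc(L)$.
\end{theorem}

The rank condition holds for every $L$ when the input is binary, and for the symmetric channel on an alphabet of any size. For large $L$ it is unnecessary, by Theorem \ref{large}.

\medskip\noindent{\it Proof.} Here constants may also depend on $L$. Put $R_0=\Rc(L)/2$, and consider the pairs $(\rho,Q)$ with $\rho\ge L$ and $I_\rho(Q)\ge R_0$. By (\ref{sizes}), $\rho\le C$. Fix $y_0\in\cY$. Let $\tau(y_0)=1$, and let $\tau(y)=\eta$ for $y\ne y_0$, where $\eta$ is small. Then $\pi\ge c$ and $q^*(y)\asymp\eta$ for $y\ne y_0$. Consequently, for every function $g$,
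\begin{equation}\label{varstar}
\Var_{q^*}g\asymp\eta\sum_y(g(y)-g(y_0))^2\asymp\eta\,\Var_q\,g .
\end{equation}
Thus $|\Lambda^*_x|\le C$, $\Var_{q^*}\ell_x^*\le C\eta$ and $I^*\asymp\chi^*\asymp\eta$.

\emph{Rates close to $I_L(Q)$.} Take $\rho=L$. The matrix $[\ell_x^*(y)]$ arises from $[W(y|x)^{1/k}]$ by row and column scalings that are bounded above and below. Also $\sum_xQ^*(x)\ell_x^*\equiv1$. Under the rank condition, (\ref{varstar}) therefore gives
\[
\Var_{q^*}\Big(\sum_xv_x\ell_x^*\Big)\ge c\eta\min_\lambda\Big|\sum_x(v_x-\lambda Q^*(x))\ell_x^*\Big|^2\ge c\eta\min_\lambda|v-\lambda Q^*|^2 .
\]
So the starred triple is weak, of type (b) or (c), with $\eps\asymp\eta$ and with $A$ independent of $Q$ and $\eta$. Choose $\eta$ so small that Theorem \ref{weak} applies and $r\le I^*/2$. Lemma \ref{genie} with $f=Lr$ gives a $\delta>0$ such that
\begin{equation}\label{step1}
E^*(R,L,Q)\le\Er(R,L,Q)\qquad\text{if }R\ge R_0\text{ and }R\ge I_L(Q)-\delta .
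\end{equation}

\emph{Lower rates.} Suppose that $R_0\le R\le I_L(Q)-\delta$. For a $\delta'\le\delta/2$ to be fixed below, choose $\rho>L$ with $I_\rho(Q)=R+\delta'$. By uniform continuity, $\nu-k\ge c_\delta>0$.

Apply Lemma \ref{exch} to the starred triple, with a new value of $\eta$, and to codes whose types tend to $Q^*$. The variable $K=\E_{q^*}\prod_i(\ell^*_{X_i})^{\nu/k}$ is $1+O(\eta)$, so $\E\ln K\ge\E K-1-C\eta^2$. By Jensen's inequality and Taylor's formula,
\[
\E K\ge\Big(\sum_xQ^*(x)\E_{q^*}(\ell_x^*)^{\nu/k}\Big)^k\ge1+c\,c_\delta\eta .
\]
For small $\eta$, the hypothesis of Lemma \ref{genie} thus holds with $r=0$ and some $f>0$ independent of $Q$, $R$ and $\delta'$. Now fix $\delta'$ below the uniform lower bound on $\pi I^*$. We obtain a $\gamma>0$ such that
\begin{equation}\label{step2}
E^*(R,L,Q)\le\Esp(R,Q)-\gamma\qquad\text{if }R_0\le R\le I_L(Q)-\delta .
\end{equation}

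By continuity, $\Esp(R)-\Er(R,L)<\gamma$ on an interval just below $\Rc(L)$. On that interval, (\ref{step1}) and (\ref{step2}) give $E^*(R,L,Q)\le\Er(R,L)$ for every $Q$. $\Box$

\section{Comparison with the Expurgated Exponent}

Let $d(x_1,\dots,x_k)=-\ln\sum_y\prod_iW(y|x_i)^{1/k}$. Theorem 2 of \cite{Merhav} states that, for every $Q$,
\begin{equation}\label{ex}
E^*(R,L)\ge\min_P\big[\E_Pd+D(P\|Q^k)\big]-LR .
\end{equation}
The minimum is over the laws $P$ on $\cX^k$ with all marginals equal to $Q$ and multi--information $D(P\|Q^k)\le LR$. This bound shows that the order of the threshold in Theorem \ref{large} cannot be lowered.

\begin{theorem}
There is a constant $c>0$, depending only on $W$, such that $E^*(R,L)>\Er(R,L)$ for all $L\ge1$ and $0<R<c/L^3$.
\end{theorem}

\noindent{\it Proof.} Let $Q$ maximize $\Er(R,L,Q)$. By (\ref{opt}), for small $c$ we have $\Er(R,L)=E_0(L,Q)-LR$, and the tilted triple with $\rho=L$ has $\chi\asymp k^{-2}$. Put $K=\E_q\prod_i\ell_{x_i}$, so that $K\asymp1$. Then $P^\circ=Q^kK$ is a probability law, and (\ref{tilt}) gives
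\[
\E_Pd+D(P\|Q^k)=E_0(L,Q)+D(P\|P^\circ).
\]
The right side of (\ref{ex}) therefore exceeds $\Er(R,L)$ whenever $LR<D(P^\circ\|Q^k)$.

Under $Q^k$, the variables $\kappa_{ij}=\mathrm{Cov}_q(\ell_{X_i},\ell_{X_j})$, $i<j$, are the orthogonal second order terms in the Hoeffding decomposition of $K$. Comparing the Frobenius norm of a covariance matrix with its trace gives $\E\kappa_{12}^2\ge\chi^2/|\cX|$. Hence
\[
D(P^\circ\|Q^k)=\E K\ln K\ge c\,\Var K\ge c\binom k2\chi^2\ge c/k^2 .\qquad\Box
\]

\section{Future Work}

The natural complete statement would be that $E^*(R,L)$ is the larger of the random coding and expurgated exponents at every rate. We have neither proved nor disproved it. We locate $R^*(L)$ only up to a constant factor, and we do not determine $E^*(R,L)$ for $0<R<R^*(L)$.

Two narrower questions also remain. We do not know whether the rank condition in Theorem \ref{fixed} can be dropped for the finitely many $L\ge2$ for which Theorem \ref{large} does not already give its conclusion. Channels with zero transition probabilities are not covered by our proofs.

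\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

\noindent{\it Proof of Theorem \ref{weak}.} Constants now depend only on $A$ and $|\cX|$. After they are fixed, $B$ is taken large, and then $\eps_0$ is taken small in terms of $B$. The word ``bounded'' and the symbol $O(1)$ mean bounded independently of $n$. We use three scales,
\[
m=B_1n\eps^2,\qquad h=B_2nr/k,\qquad \Gamma=c_0n\eps/k ,
\]
where $B_1,B_2$ are large constants and $c_0$ is a small constant fixed in A.3. Since $k^2\eps\le A$,
\begin{equation}\label{scales}
km\le Cnr/B,\qquad n\eps^2\le Ch/B_2,\qquad \Gamma\ge cn\eps^{3/2},\qquad h\le CB\sqrt\eps\,\Gamma,\qquad hn\eps\le CB\,\Gamma^2 .
\end{equation}
In particular, $m\ln^2(1/\eps)$ is as small as we wish relative to both $nr$ and $\Gamma$.

Suppose that the theorem fails. Along a subsequence, $F_k\le M^ke^{-\delta n}$ for some $\delta>0$. We shall derive a contradiction.

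Regard functions on $\cY$ as vectors in $L^2(q)$ modulo constants, with squared norm $\Var_q$. For a letter $a$, put $\Theta_a=(\ell_a-1,\eps e_a)$, where $e_a$ is a unit vector of $\mathbb R^{\cX}$. For a word, let $\Theta(\bx)$ be the direct sum of the $\Theta_{x_t}$, and define $\Lambda(\bx)$ likewise. Then $\|\Theta(\bx)\|^2\le2n\eps$. Vectors lacking the second component are padded with zero.

Call a family of vectors $(f_a)$ \emph{dominated} if $\|\sum_av_af_a\|\le C\|\sum_av_a\Theta_a\|$ for all $v$. Equivalently, $f_a$ is the image of $\Theta_a$ under an operator of norm at most $C$.

\subsection*{A.1 Absence of clusters}

\begin{lemma}\label{clusters}
Fix an integer $d$.

(i) Uniformly over subspaces of dimension at most $d$, only a bounded number of the vectors $\Theta(\bx)$, $\bx\in\cC$, have a projection of squared norm greater than $h$.

(ii) Let $\cP\subseteq\cC$, and let $\mathsf A$ be an operator of norm at most one. The fraction of pairs in $\cP^2$ with $\ip{\Theta(\bx)}{\mathsf A\Theta(\bx')}^2>h(4n\eps/d+2h)$ is $O(|\cP|^{-1/d})$.
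\end{lemma}

\noindent{\it Proof.} (i) By using a net, it suffices to bound the number of codewords with $\ip{w}{\Theta(\bx)}\ge\sqrt h/2$ for a unit vector $w$. If this number is unbounded, apply Lemma \ref{exch} to these codewords. Put $\bar\ell=\sum_a\mu(a)\ell_a$ and $\Delta=\Var_q\bar\ell$. The average of any $p$ of the selected vectors has squared norm at least $h/4$. Letting $n$ and then $p$ tend to infinity gives $\E\Delta\ge h/(4n)-\eps^2\ge h/(8n)$.

Condition on $\mu$, and let $K=\E_q\prod_{i\le k}\ell_{X_i}\in[e^{-A},e^A]$. By Taylor's formula, $\E K=\E_q\bar\ell^k\ge1+ck^2\Delta$. For $G=\prod_{i=2}^k\ell_{X_i}$ we have
\[
\E\,\E_q(G-1)^2=\E_q\big[(\E_\mu\ell^2)^{k-1}-\bar\ell^{2(k-1)}\big]+\E_q(\bar\ell^{k-1}-1)^2\le C(k\eps+k^2\Delta).
\]
Since $K=\E_qG+\E_q[(\ell_{X_1}-1)(G-1)]$, the Efron--Stein inequality gives $\Var K\le Ck\eps(k\eps+k^2\Delta)$. Now $k^2\Delta\le A$, and $k\eps$ is small. Therefore
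\[
\E\ln K\ge\ln\E K-C\,\Var K\ge ck^2\Delta-Ck^2\eps^2 .
\]
The average of the right side over $\mu$ is at least $kr$ when $B_2$ is large. By Lemma \ref{exch}, this contradicts our assumption on $F_k$.

(ii) Draw $\bx_1,\dots,\bx_d,\bx'$ independently from $\cP$. By (i), the following holds except with probability $O(1/|\cP|)$. Each $\Theta(\bx_i)$ has squared projection at most $h$ on the span of its predecessors, and so does $\Theta(\bx')$ on the span of the vectors $\mathsf A^T\Theta(\bx_i)$. The matrix with columns $\Theta(\bx_i)$ then has norm at most $\sqrt{2n\eps}+\sqrt{dh}$. Hence
\[
\sum_i\ip{\Theta(\bx_i)}{\mathsf A\Theta(\bx')}^2\le(4n\eps+2dh)h,
\]
so not all $d$ pairs $(\bx_i,\bx')$ exceed the threshold. By Jensen's inequality, the probability that all of them do is at least the $d$th power of the fraction in question. $\Box$

\subsection*{A.2 Selecting pairs}

Let $q_1,\dots,q_n$ be distributions with $q_t\asymp q$. Put $\phi_{t,a}=\ell_a/\E_{q_t}\ell_a-1\in L^2(q_t)$. For a pair $(\bx,\bx')$, define
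\[
\kappa_t=\ip{\phi_{t,x_t}}{\phi_{t,x'_t}},\qquad K=\prod_t(1+\kappa_t),\qquad \sigma=\sum_t\kappa_t,\qquad \tilde\sigma=\sigma+\eps^2\,\#\{t:x_t=x_t'\}.
\]
We have $\Var_{q_t}\asymp\Var_q$ and $|\E_{q_t}\ell_a-1|\le C\sqrt\eps$. It follows that
\begin{equation}\label{equiv}
\Big\|\sum_av_a\phi_{t,a}\Big\|^2+\eps^2|v|^2\asymp\Big\|\sum_av_a\Theta_a\Big\|^2 .
\end{equation}

For each $t$, let $\Psi_{t,a}=(\Psi^1_{t,a},\dots,\Psi^D_{t,a})\in L^2(q_t)^D$ be a dominated family, where $0\le D\le k$. Let $b\in\mathbb R^{2D}$ have the coordinates
\[
\sum_t\frac{\ip{\Psi^l_{t,x_t}}{\phi_{t,x_t'}}}{1+\kappa_t}\quad\text{and}\quad\sum_t\frac{\ip{\phi_{t,x_t}}{\Psi^l_{t,x'_t}}}{1+\kappa_t},\qquad l\le D .
\]
The \emph{score} of the pair is $V=\ln K-|b|^2/\Gamma$.

\begin{lemma}\label{pairs}
Let $\cP\subseteq\cC$ with $|\cP|\ge e^{nr/2}$. There is a set of pairs of distinct codewords, forming a fraction $e^{-\beta}$ of $\cP^2$, on which $V\ge\beta+g-o(n)$. It can be chosen in either of two ways:

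(i) with $g\ge0$ and $\beta\le C\min\{m+m^{3/4}g^{1/4},\ m\ln^2(1/\eps)\}+o(n)$;

(ii) with $g=-C_1h$ and $\beta\le1$, where $C_1$ is a constant.

\noindent If $D=0$ and $q_t=q$, then along a subsequence the pairs in (i) can be chosen with joint types tending to a symmetric matrix.
\end{lemma}

\noindent{\it Proof.} Let $\hat b$ be $b$ without the denominators. Let $H$ be the matrix with entries $\sum_t\ip{\Psi^l_{t,x_t}}{\Psi^{l'}_{t,x'_t}}$, and put $T=|\hat b|+\|H\|$, with the operator norm. All single--letter vectors have norm at most $C\sqrt\eps$. So inserting the denominators $1+\kappa_t$ changes $\sigma$, $\hat b$ and $H$ by at most $Cn\eps^2$, and $|\ln K-\sigma|\le Cn\eps^2$. Expectations and probabilities over pairs refer to the uniform law on $\cP^2$.

For (ii), apply Lemma \ref{clusters}(ii) with $d=\lceil n\eps/h\rceil$ to $\sigma$ and to a net of linear forms in $\hat b$. All but a vanishing fraction of the pairs have $|\sigma|+|\hat b|\le Ch$. Hence $V\ge-C_1h$ on them, by (\ref{scales}).

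We prove (i) in five steps. The pairs with equal indices may be deleted at the end, because $1/|\cP|$ is exponentially smaller than $e^{-\beta}$.

\medskip\noindent\emph{Step 1: a PSD kernel.} For $\zeta=(\zeta_1,\zeta_2)\in\mathbb C^{2D}$, extend inner products bilinearly and put
\[
\kappa_t(\zeta)=\ip{\phi_{t,x_t}+\zeta_1\cdot\Psi_{t,x_t}}{\phi_{t,x'_t}+\zeta_2\cdot\Psi_{t,x'_t}},\qquad K(z,\zeta)=\prod_t(1+z\kappa_t(\zeta)).
\]
Let $\Gamma_1=\Gamma/4$. Let $\omega\sim\mathcal N(0,1/m)$ and $\xi\sim\mathcal N(0,I_{2D}/\Gamma_1)$ be independent, and define
\[
G(\bx,\bx')=\E_{\omega,\xi}K(e^{i\omega},i\xi)=\sum_{\mathcal T\subseteq\{1,\dots,n\}}e^{-|\mathcal T|^2/2m}\ip{f_{\mathcal T}(\bx)}{f_{\mathcal T}(\bx')}.
\]
Here $f_{\mathcal T}(\bx)=\E_\xi\bigotimes_{t\in\mathcal T}(\phi_{t,x_t}+i\xi_1\cdot\Psi_{t,x_t})$ is real, by the symmetry of $\xi$. Thus $G$ is PSD, and the empty set alone shows that $\E G\ge1$.

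Shift the Gaussian contours, first in $\xi$ and then, for each $\xi$, in $\omega$. For every real vector $\theta$ and every real function $\gamma=\gamma(\xi)$, this gives
\begin{equation}\label{shift}
|G|\le e^{\Gamma_1|\theta|^2/2}\,\E_{\omega,\xi}\Big[e^{m\gamma^2/2}\,\big|K(e^{-\gamma+i\omega},\theta+i\xi)\big|\Big].
\end{equation}
We shall use $|1+w|\le\exp(\Re w+|w|^2/2)$ and $\ln^2(1+u)\le u$ for $u\ge0$. Let $\alpha\le1/2$ be a small constant, fixed in Step 4 before $B_1$ is chosen. Put $S=|\sigma|+\alpha T$. Call a pair \emph{near} if $S\le m/100$, and \emph{far} otherwise.

\medskip\noindent\emph{Step 2: near pairs satisfy $|G|\le O(1)e^V$.} Take $\theta=-b/\Gamma_1$ and $\gamma=\ln(1+|\xi|^2)$, and write $z=e^{-\gamma+i\omega}$ and $\zeta=\theta+i\xi$. Then $K(z,\zeta)=K\prod_t(1+w_t)$, where $w_t=(z\kappa_t(\zeta)-\kappa_t)/(1+\kappa_t)$. We have
\[
\sum_tw_t=(z-1)\sigma_1+z\,\zeta\cdot b+z\,\zeta_1^TH_1\zeta_2 ,
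\]
where $\sigma_1$ and $H_1$ are $\sigma$ and $H$ with the denominators inserted. For a near pair, $|\sigma_1|\le m/50$ and $|b|,\|H_1\|\le Cm$. Hence $|\theta|\le1$ and $|\theta||b|\le m/50$. Also $|\Re z-1|\le\omega^2/2+|\xi|^2$ and $|\Im z|\le|\omega|$. Therefore
\[
\Re\sum_tw_t\le\theta\cdot b+m\omega^2/8+Cm(|\theta|^2+|\xi|^2),\qquad |w_t|\le C\eps(|\omega|+|\theta|+|\xi|).
\]
For large $B_1$, the integrand of (\ref{shift}) is thus at most
\[
K\exp\{\theta\cdot b+m\omega^2/4+Cm(|\theta|^2+|\xi|^2)\}.
\]
Since $Cm\le\Gamma_1/4$, integration gives $|G|\le O(1)K\exp\{\theta\cdot b+\frac34\Gamma_1|\theta|^2\}=O(1)e^V$.

\medskip\noindent\emph{Step 3: far pairs.} Let $\gamma_0$ solve $Se^{-\gamma_0}=m\gamma_0$, and put
\[
\Phi(S)=\min_\gamma\big(Se^{-\gamma}+m\gamma^2/2\big)=m\gamma_0+m\gamma_0^2/2 .
\]
For a far pair, $1/150\le\gamma_0\le C\ln(1/\eps)$. Take $\theta=0$ and $\gamma=\gamma_0+\ln(1+|\xi|^2/\alpha^2)$. We have
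\[
\Big|\sum_t\kappa_t(i\xi)\Big|\le|\sigma|+T(|\xi|+|\xi|^2)\le S(1+|\xi|^2/\alpha^2),\qquad|\kappa_t(i\xi)|\le C\eps(1+|\xi|^2).
\]
So $|K(e^{-\gamma+i\omega},i\xi)|\le\exp\{Se^{-\gamma_0}+Cn\eps^2\}$. Moreover,
\[
m\gamma^2/2\le m\gamma_0^2/2+m(\gamma_0+1)|\xi|^2/\alpha^2\le m\gamma_0^2/2+\Gamma_1|\xi|^2/4 .
\]
Hence $|G|\le O(1)\exp\{\Phi(S)+Cn\eps^2\}$.

\medskip\noindent\emph{Step 4: choice of the set.} Suppose first that $\E[|G|;\text{far}]<1/n$. By Step 2, $\E[e^V;\text{near}]$ is bounded away from zero. Split the range of $V$, which has length $O(n)$, into unit intervals. One of them gives a set with $V\ge\beta-o(n)$. As $V\le m$ on near pairs, (i) holds with $g=0$.

Suppose now that $\E[|G|;\text{far}]\ge1/n$. By Step 3, there is an $S_0\ge m/100$ with
\[
\Pr\{S\ge S_0\}\ge\exp\{-\Phi(S_0)-Cn\eps^2-o(n)\}.
\]
Let $J$ be an even integer nearest to $m\gamma_0(S_0)$, so that $J\ge m/200$. Since $S_0=m\gamma_0e^{\gamma_0}$,
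\begin{equation}\label{mom}
\E S^J\ge(J/e)^J\exp\{J^2/2m-Cn\eps^2-o(n)\}.
\end{equation}

Let $f,f'$ be direct sums over $t$ of dominated families. By (\ref{equiv}), each of their kernels is $\preceq C\tilde\sigma$. The Cauchy--Schwarz inequality and the Schur product theorem give
\[
\E\ip{f(\bx)}{f'(\bx')}^J=\ip{\E f^{\otimes J}}{\E f'^{\otimes J}}\le\|\E f^{\otimes J}\|\,\|\E f'^{\otimes J}\|\le C^J\,\E\tilde\sigma^J .
\]
Using nets of bounded size, we get $\E T^J\le C^J\E\tilde\sigma^J$ for large $n$. Likewise $\E\sigma^J\le\E\tilde\sigma^J$, because $0\preceq\sigma\preceq\tilde\sigma$. By Minkowski's inequality, $\E S^J\le(1+C\alpha)^J\E\tilde\sigma^J$, where $C$ does not depend on $\alpha$. Since $J^2/m\ge J/200$, we can choose $\alpha$ small and then $B_1$ large so that (\ref{mom}) yields
\begin{equation}\label{mom2}
\E\tilde\sigma^J\ge(J/e)^Je^{J^2/3m}.
\end{equation}

The kernel $\tilde\sigma^{J+1}$ is PSD, so its mean is nonnegative. Hence
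\[
\E\tilde\sigma^J\le1+\E|\tilde\sigma|^{J+1}\le1+2\E\tilde\sigma_+^{J+1}\le1+Cn\,\E\tilde\sigma_+^J .
\]
Some level set $\{\sigma_0-1\le\tilde\sigma\le\sigma_0\}$ with $\sigma_0\ge1$ therefore carries a fraction $e^{-o(n)}$ of $\E\tilde\sigma^J$. By Markov's inequality and $\E T^J\le C^J\E\tilde\sigma^J$, at least half of its pairs have $T\le2C\sigma_0$. These pairs form our set. By (\ref{mom2}),
\begin{equation}\label{beta}
0\le\beta\le J\ln(e\sigma_0/J)-J^2/4m\le m\ln^2(200e\sigma_0/m).
\end{equation}
In particular, $\sigma_0\ge J/e\ge m/600$. Also $\beta\le Cm\ln^2(1/\eps)$, since $\sigma_0\le Cn\eps$. With $u=\sigma_0/J$,
\[
\sigma_0-\beta\ge J(u-1-\ln u)+J/800\ge\sigma_0/3200 ,
\]
as one checks separately for $u\le4$ and $u\ge4$. Thus $\ln K\ge\beta+\sigma_0/4000$ on the set, when $B_1$ is large.

It remains to bound $|b|^2/\Gamma$. On the set, $|b|\le C\sigma_0$. Let $\eta$ be a small constant. By (\ref{scales}) and Lemma \ref{clusters}(ii), there is a $d$, depending on $B$ and $\eta$ but not on $\eps$ or $k$, such that $\Pr\{\tilde\sigma>\eta\Gamma\}=O(e^{-nr/2d})$. For small $\eps$ this is less than $e^{-\beta}$. So $\sigma_0\le\eta\Gamma+1$, and $|b|^2/\Gamma\le\sigma_0/8000$. Thus $V\ge\beta+g$ with $g=\sigma_0/8000$, and (\ref{beta}) gives the bound on $\beta$ in (i).

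\medskip\noindent\emph{Step 5: symmetry when $D=0$ and $q_t=q$.} Let $G_n$ be PSD kernels with $\E G_n>0$, whose negative parts have mean $o(\E G_n)$. Weight the joint type $N$ of a pair by $G_n/\E G_n$. Along a subsequence, the resulting measures converge to a probability measure $\lambda$ on matrices.

Choose $N_0$ of largest Frobenius norm in the support of $\lambda$, with singular value decomposition $N_0=O_1\Sigma O_2^T$. Put $N_i=O_i\Sigma O_i^T$ for $i=1,2$. Apply the Cauchy--Schwarz inequality as in Step 4, after tensoring with vectors that represent $G_n$. For every even $p$,
\[
\Big(\int\ip{N_0}{N}^p\,d\lambda\Big)^2\le\int\ip{N_1}{N}^p\,d\lambda\int\ip{N_2}{N}^p\,d\lambda .
\]
Letting $p\to\infty$, we find $N$ in the support and $i\in\{1,2\}$ with $|\ip{N_i}{N}|\ge\|N_0\|_F^2$. Since $\|N\|_F\le\|N_0\|_F=\|N_i\|_F$, we get $N=\pm N_i$. The sign is positive, because the entries of $N$ sum to one and $N_i$ is PSD. Slowly shrinking neighborhoods of this symmetric PSD matrix carry at least a fraction $n^{-1/2}$ of $\E G_n$.

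In the second case of Step 4, take $G_n=\tilde\sigma^J$. On these neighborhoods $\tilde\sigma\ge-o(n)$, so negative values contribute negligibly to (\ref{mom2}). The level set can therefore be chosen inside them.

In the first case, take $G_n=G$. The far pairs contribute at most $1/n$, so it suffices to check that $G>0$ on near pairs. The function $\psi(\zeta)=\sum_t\ln(1+e^\zeta\kappa_t)$ satisfies $|\psi'|,|\psi''|\le m/10$ for $|\Re\zeta|\le1$. Choose a real $\zeta_0\in[-1,1]$ with $\psi'(\zeta_0)+m\zeta_0=0$. Shifting the contour to $\zeta_0$ gives
\[
G=e^{\psi(\zeta_0)+m\zeta_0^2/2}\,\E_\omega e^{\varrho(\omega)},\qquad|\varrho(\omega)|\le m\omega^2/20 .
\]
Now $|\E e^{\varrho}-1|\le(9/10)^{-1/2}-1<1$, and $G$ is real. Hence $G>0$. $\Box$

\subsection*{A.3 Selecting $k$--tuples}

\emph{The families $\Psi$.} In case (c) we take $D=0$. In cases (a) and (b), put $\tilde\Lambda_a=\Lambda_a-\sum_{a'}Q(a')\ell_{a'}\Lambda_{a'}$. Then $|\tilde\Lambda_a|\le C/k$ and $\E_q\tilde\Lambda_a^2\le C\eps$.

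The family $(\ell_a\tilde\Lambda_a)$ is dominated. In case (a), this holds because $|\ell_a\tilde\Lambda_a-(\ell_a-1)|\le C\eps$. In case (b), $\sum_aQ(a)\ell_a\tilde\Lambda_a=0$, and so
\[
\Var_q\Big(\sum_av_a\ell_a\tilde\Lambda_a\Big)\le C\eps\min_\lambda|v-\lambda Q|^2\le C\,\Var_q\Big(\sum_av_a\ell_a\Big).
\]

Given $\bx_1,\dots,\bx_{j-1}$, let $q_t$ be proportional to $q\prod_{l<j}\ell_{x_{l,t}}$. Take $D=j$, and define
\[
\Psi^j_{t,a}=\frac{\ell_a(\tilde\Lambda_a-c_{t,a})}{\E_{q_t}\ell_a},\qquad
\Psi^l_{t,a}=\sqrt k\,\Big(\frac{g_{l,t}}2-\E_{q_t}[g_{l,t}\phi_{t,a}]\Big)\phi_{t,a}\quad(l<j).
\]
Here $c_{t,a}$ makes $\Psi^j_{t,a}$ have mean zero under $q_t$, and $g_{l,t}$ is $\tilde\Lambda_{x_{l,t}}$ centered under $q_t$.

Since $|c_{t,a}|\le C\sqrt\eps$ and $|\E_{q_t}\ell_a-1|\le C\sqrt\eps$, the family $\Psi^j_t$ is dominated. Since $|g_{l,t}|\le C/k$ and $|\E_{q_t}[g_{l,t}\phi_{t,a}]|\le C\sqrt\eps/k$, each $\Psi^l_t$ with $l<j$ is dominated with constant $C/\sqrt k$. Hence $\Psi_t$ is dominated, uniformly in $k$.

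\medskip\noindent\emph{The construction.} We build a tree. A node at level $j$ consists of codewords $\bx_1,\dots,\bx_{j-1}$ and a set $\cP$ of candidates. The root has $j=1$ and $\cP=\cC$.

At a node with $j<k$, apply Lemma \ref{pairs} to $\cP$, obtaining a set of pairs with parameters $\beta_j,g_j$. Use option (i) until $\sum_{l<j}(k-l)g_l$ has reached $C_1k^2h$, and option (ii) from then on. In case (c), use the symmetric version of (i).

Each $\bx_j\in\cP$ that is the first member of at least $e^{-\beta_j}|\cP|/2$ selected pairs defines a child. The candidates of this child are the partners of $\bx_j$, with one exception. We delete those $\bx$ for which $\Theta(\bx)$ has squared projection greater than $h$ on the span of the vectors $\Theta(\bx_l),\Lambda(\bx_l)$, $l\le j$. By Lemma \ref{clusters}(i), a bounded number are deleted. At level $k$, every candidate completes a \emph{selected tuple} $(\bx_1,\dots,\bx_k)$.

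We check that the candidate sets stay large enough. For the steps of kind (i) other than the last one, H\"older's inequality gives
\[
\sum_jg_j^{1/4}\le\Big(\sum_j(k-j)g_j\Big)^{1/4}\Big(\sum_j(k-j)^{-1/3}\Big)^{3/4}\le C(k^2h)^{1/4}k^{1/2}.
\]
Consequently, along every path and at every stage,
\[
\sum_j\beta_j\le C\big[km+(km)^{3/4}(nr)^{1/4}+m\ln^2(1/\eps)\big]+o(n).
\]
By (\ref{scales}), this is at most $nr/3$ when $B$ is large and $\eps$ is small. Thus $|\cP|\ge e^{nr/2}$ at every node.

The switching rule ensures that $\sum_j(k-j)g_j\ge0$ for every selected tuple. At each node, the children account for at least half of the selected pairs. Jensen's inequality and backward induction on the level therefore give
\begin{equation}\label{count}
\sum_{\text{selected tuples}}\exp\Big\{\sum_j(k-j)\beta_j\Big\}\ge M^ke^{-o(n)}.
\end{equation}
Indeed, the corresponding sum below a node of level $j$ is at least $|\cP|^{k-j+1}/O(1)$.

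\medskip\noindent\emph{Strong convexity.} Every selected tuple satisfies
\begin{equation}\label{gram}
\Big\|\sum_iv_i\Lambda(\bx_i)\Big\|^2\ge cn\eps|v|^2\qquad(v\in\mathbb R^k).
\end{equation}
In case (a), the vectors $\Lambda(\bx_i)$ are within squared distance $Ch$ of mutually orthogonal vectors of squared norm at least $cn\eps$. This proves (\ref{gram}), because $kh=B_2nr$ is much smaller than $n\eps$.

In cases (b) and (c), $k\le A$. The matrix $\ip{\Theta(\bx_i)}{\Lambda(\bx_l)}$ has entries of size at most $Cn\eps$ and diagonal entries at least $cn\eps$. Its entries with $l<i$ have size at most $C\sqrt{hn\eps}$, which is much smaller than $n\eps$. Being nearly triangular, it has least singular value at least $cn\eps$, and (\ref{gram}) follows.

For $s\ge0$ with $\sum_is_i\le k$, each factor of $q^s$ is within a constant factor of $q$. By (\ref{gram}), the Hessian of $Z$ on this set is at least $c_1n\eps$ times the identity, for a constant $c_1$ that does not depend on $c_0$. We fix $c_0=2c_1/9$.

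\medskip\noindent\emph{The value of a tuple.} We claim that every selected tuple satisfies
\begin{equation}\label{value}
\min_{s\ge0,\ \sum s_i=k}Z(s)\ge\sum_j(k-j)\beta_j-o(n).
\end{equation}
In case (c) the joint type is asymptotically symmetric. The minimum is then $Z(1,1)+o(n)=\ln K+o(n)$, and (\ref{value}) follows from Lemma \ref{pairs}.

In the other cases, put $f_i=\ell_{\bx_i}\exp\{\theta_i\sum_t\tilde\Lambda_{x_{i,t}}(y_t)\}$. When $\sum_i\theta_i=0$, we have $Z(\mathbf 1+\theta)=\ln\E_{q^n}\prod_if_i$. Let $\E^j$ denote expectation under the product measure proportional to $q^n\prod_{l<j}f_l$. Telescoping gives, for all $\theta$,
\[
\ln\E_{q^n}\prod_if_i=\sum_i\ln\E_{q^n}f_i+\sum_{j<i}u_{ji}(\theta),\qquad u_{ji}(\theta)=\ln\frac{\E^j[f_jf_i]}{\E^jf_j\,\E^jf_i}.
\]
The first sum vanishes at $\theta=0$. Its partial derivatives there agree up to $o(n)$, because all types tend to $Q$.

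Let $K_{ji}$, $b_{ji}$ and $V_{ji}$ be the quantities of the pair $(\bx_j,\bx_i)$ at level $j$. Then $u_{ji}(0)=\ln K_{ji}$. Direct differentiation at $\theta=0$ shows the following.
\begin{itemize}
\item The derivatives of $u_{ji}$ in $\theta_j$ and $\theta_i$ are the two coordinates of $b_{ji}$ that belong to $\Psi^j$.
\item For $l<j$, its derivative in $\theta_l$ is $k^{-1/2}$ times the sum of the two coordinates that belong to $\Psi^l$.
\end{itemize}
The gradient $\nabla$ of $\sum_{j<i}u_{ji}$ is thus a sum of three vectors. By the Cauchy--Schwarz inequality, each has squared norm at most $k\sum_{j<i}|b_{ji}|^2$. Strong convexity now gives
\[
\min Z\ge\sum_{j<i}\ln K_{ji}-\frac{|\nabla|^2}{2c_1n\eps}-o(n)\ge\sum_{j<i}V_{ji}-o(n)\ge\sum_j(k-j)(\beta_j+g_j)-o(n).
\]
This proves (\ref{value}).

\subsection*{A.4 The error events are almost disjoint}

Fix a selected tuple, and let $s$ and $a$ be as in Lemma \ref{kwords}, with $\nu=k$. Then $D(q^s\|q^n)=ka-Z(s)$. Strong convexity on the segment from $0$ to $s$ gives $D(q^s\|q^n)\ge c_1n\eps k/2$. Since $Z(s)\ge-o(n)$ by (\ref{value}), we obtain $a\ge cn\eps$ and $D(q^s\|q^n)\le2ka$.

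Let $w$ be the direct sum of the vectors $q^s_t/q-1$, where $q^s_t$ is the $t$th factor of $q^s$. These densities are bounded by a constant, so $\|w\|^2\le CD(q^s\|q^n)\le Cka$. Use $\ln\ell\le\ell-1$ and Lemma \ref{clusters}(i). All codewords except at most $N=O(1)$ satisfy
\[
\E_{q^s}\Lambda_{\bx}\le\ip{w}{\Theta(\bx)}\le\sqrt{Ckah}=\sqrt{CB_2\,a\,nr}\le a/4 .
\]
Under $q^s$, each $\Lambda_{\bx}$ is a sum of independent terms of size at most $A$, with total variance at most $Cn\eps$. By Bernstein's inequality, it deviates from its mean by $a/4$ or more with probability at most $2e^{-cn\eps}$. For small $\eps$ this is $o(1/M)$.

Hence there is a set $\Omega$, with $q^s(\Omega)\to1$, on which all words of the tuple have $\Lambda_{\bx}>a/2$ and at most $N$ codewords do. For $\by\in\Omega$, the words of the tuple are therefore among the $N$ highest ranked codewords. So each $\by$ belongs to the sets $\Omega$ of at most $N^k$ selected tuples. Lemma \ref{kwords}, (\ref{value}) and (\ref{count}) now yield
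\[
F_k(\cC)\ge\E_{q^n}\ell_{(k)}^k\ge N^{-k}\sum_{\text{selected tuples}}\E_{q^n}\Big[1_\Omega\min_i\ell_{\bx_i}^k\Big]\ge M^ke^{-o(n)}.
\]
This contradicts $F_k\le M^ke^{-\delta n}$, and Theorem \ref{weak} is proved. $\Box$

\end{document}
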